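\documentclass[a4paper,11pt]{article}

\usepackage[english]{babel}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\setlist{itemsep=0.1pt}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\Lat}{\mathfrak{L}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\AS}{\mathrm{AS}}
\newcommand{\IHX}{\mathrm{IHX}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Tet}{\mathrm{Tet}}

\title{Torsion of every prime order in the Goussarov--Habiro theory of homology cylinders}
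\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Clasper surgery maps modules of Jacobi diagrams onto the graded quotients of the Goussarov--Habiro filtration of homology cylinders. Habiro conjectured that this surgery map is an isomorphism. This holds over $\Q$, and the known failures over $\Z$ occur at the prime $2$. The only primes known to appear in the torsion of the graded quotients are $2$ and $3$. We prove that, for every odd prime $p$, the kernel of the surgery map contains an element of order $p$, and that the graded quotients contain elements of order $p$ in infinitely many degrees. The second statement also holds for knots in the $3$--sphere up to grope cobordism. Both results come from comparing diagrams with legs to the diagrams without legs that describe null surgeries on knots.
\end{abstract}

\tableofcontents

\section{Introduction}

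Finite type invariants were first studied for knots, by Vassiliev and Goussarov, and then for homology spheres, by Ohtsuki. Each of these theories comes with a filtration, and with a module of diagrams that maps onto the associated graded module. The basic problem is to decide whether this map is injective. With rational coefficients, the Kontsevich integral and the Le--Murakami--Ohtsuki (LMO) invariant show that it is. These invariants have denominators at every prime, so they do not settle the problem with integral coefficients.

For general $3$--manifolds, the theory is due to Goussarov and Habiro \cite{Gou,Hab,GGP}. It rests on the $Y_n$--equivalence relations, generated by surgeries on connected claspers with $n$ nodes. Its central example is the monoid $\IC(\Sigma)$ of homology cylinders over a compact connected oriented surface $\Sigma$, which contains the Torelli group. The cylinders that are $Y_n$--equivalent to $\Sigma\times[0,1]$ form a submonoid $Y_n\IC(\Sigma)$, and the quotient $Y_n\IC(\Sigma)/Y_{n+1}$ is a finitely generated abelian group. For $n\geq2$, there is a surjective \emph{surgery map}
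\[
\s_n:\A_n(\Sigma)\longrightarrow Y_n\IC(\Sigma)/Y_{n+1}.
\]
When $\Sigma=\Sigma_{g,1}$ has genus $g$ and one boundary component, $\A_n(\Sigma)$ can be described as the $\Z$--module of connected Jacobi diagrams with $n$ trivalent vertices whose legs are colored by the elements of a symplectic basis of $H_1(\Sigma)$; see \cite{NSS1}. Habiro conjectured in \cite[Section 8.5]{Hab} that $\s_n$ is an isomorphism. After tensoring with $\Q$, this is proved by means of the LMO functor \cite{CHM,HM}.

The integral structure is known in degrees $1$ and $2$ by work of Massuyeau and Meilhan \cite{MM1,MM2}. Nozaki, Sato and Suzuki determined it in degrees $3$ and $4$ and found elements of order $2$ in the kernel of the surgery map \cite{NSS1,NSS2}, so the conjecture fails at the prime $2$. They later found torsion of order $3$ in $Y_6\IC(\Sigma_{g,1})/Y_7$ \cite{NSS3}. The symplectic action on the torsion is studied by Faes, Massuyeau and Sato \cite{FMS}. Up to homology cobordism, only $2$--torsion remains, as shown by Conant, Schneiderman and Teichner \cite{CST}. To our knowledge, two questions have stayed open. Does Habiro's conjecture hold once $2$, or some finite set of primes, is inverted? Does any prime $p\geq5$ appear in the torsion of the graded quotients?

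We answer both questions (Propositions \ref{propkernel} and \ref{proptorsion}, together with Lemma \ref{lemmareduction}).

\begin{theorem}\label{thmain}
Let $p$ be an odd prime.
\begin{enumerate}
\item There is an integer $n\leq(2p-1)(p^2+p+1)+4$ such that, for every $g\geq1$, the kernel of $\s_n:\A_n(\Sigma_{g,1})\to Y_n\IC(\Sigma_{g,1})/Y_{n+1}$ contains an element of order $p$.
\item There are infinitely many integers $n$ such that, for every surface $\Sigma$ with $H_1(\Sigma)\neq0$, the group $Y_n\IC(\Sigma)/Y_{n+1}$ contains an element of order $p$.\end{enumerate}
\end{theorem}

Hence Habiro's conjecture fails at every prime. The weight system of a degree $n$ invariant vanishes on the kernel of $\s_n$. So there is no prime $p$ for which the LMO functor can be replaced by an invariant with coefficients in the localization $\Z_{(p)}$ that inverts the surgery map in all degrees. In the other direction, the second point shows that, at every odd prime and in infinitely many degrees, the graded quotients contain classes that no rational invariant of that degree detects. It also has a consequence for the grope cobordism of classical knots, introduced by Conant and Teichner \cite{CT1,CT2}.

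\begin{corollary}\label{corgrope}
For every odd prime $p$, there are infinitely many integers $c$ such that the group of knots in $S^3$ up to grope cobordism of class $c$ contains an element of order $p$.
\end{corollary}

We share part of our setting with the work of Audoux and Moussard on null surgeries on knots \cite{AM}. They compare diagrams with legs to trivalent graphs labelled by functions of a variable $t$, and filter by the number of legs. They show that holonomy and automorphism relations, used outside a step of this filtration, can force a relation inside it that its own presentation does not contain. Analogous hidden relations appear here, with integral coefficients and with legs colored by a meridian. The comparison between the two kinds of diagrams then fails in both directions. With three loops, we find a diagram which is non zero modulo $p$ but is killed by a hidden relation; this gives the kernel. With seventeen loops, Patureau-Mirand \cite{PM} found, using a theorem of Vogel \cite{Vog}, a labelled graph whose rational expansion into diagrams with legs vanishes. We show that the $Y$--filtration still detects it modulo powers of $p$; this gives the torsion.

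The proofs do not determine the smallest degrees in which these phenomena occur. They also need legs that commute with each other. For this reason, they say nothing about torsion for homology spheres, or for the Vassiliev filtration of knots.

\section{Definitions and strategy}

\subsection{Definitions}

Throughout the paper, $p$ is an odd prime and $R=\Z_{(p)}$. Unless otherwise stated, modules are $R$--modules, and homology has integral coefficients.

\paragraph{Claspers.}
We follow \cite{Hab,GGP}. All our claspers are graph claspers. A \emph{Y--graph} is a connected clasper with one node and three leaves. Cutting every edge between nodes and inserting a Hopf pair of leaves turns a clasper with $n$ nodes into $n$ disjoint Y--graphs, its \emph{pieces}, and does not change the surgery. For disjoint Y--graphs $T_1,\dots,T_d$ in a compact oriented $3$--manifold $X$, set
\[
[X;T_1,\dots,T_d]=\sum_{S\subset\{1,\dots,d\}}(-1)^{d-|S|}X_{\cup_{i\in S}T_i},
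\]
where manifolds are considered up to diffeomorphism relative to the boundary. Let $\F_d(X)$ be the $R$--span of these \emph{brackets} on at least $d$ Y--graphs.

A Y--graph can be erased if one of its leaves is $0$--framed and bounds a disk disjoint from everything else. So, if $C$ is a connected clasper, surgery on a proper subset of its pieces is trivial, and the bracket of its pieces is $X_C-X$.

\paragraph{Knots as homology cylinders.}
Let $\K$ be the commutative monoid, under connected sum, of pairs $(M,K)$ where $K$ is an oriented knot in an oriented integral homology sphere $M$. Its unit is the unknot $(S^3,O)$. The exterior of $K$, marked by its meridian and preferred longitude, is a homology cylinder over an annulus whose core is the meridian. This identifies $\K$ with the monoid of homology cylinders over an annulus. Claspers are always taken in the knot exterior, and we write $\F_d$ for $\F_d$ of the exterior of $O$.

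The quotient $\K/Y_N$ is a finitely generated abelian group \cite{Gou,Hab}. We set
\[
G_N=(\K/Y_N)\otimes R,\qquad \Y_n=(Y_n\K/Y_{n+1})\otimes R,
\]
and write these groups additively. Let $G_N^j\subset G_N$ be the submodule generated by $Y_j\K$, so that $G_N^j/G_N^{j+1}=\Y_j$ for $j<N$. Let $\pi_N:R[\K]\to G_N$ be the linear extension of the projection. It vanishes on any product of two elements of augmentation zero.

\paragraph{Diagrams with legs.}
A \emph{diagram} is a connected uni-trivalent graph with a cyclic order at each trivalent vertex. Its univalent vertices are its \emph{legs}. Its \emph{degree} is the number $n$ of trivalent vertices. If it has $k$ legs, its \emph{Euler degree} is the even integer $d=n-k$, and it has $\frac d2+1$ loops. Let $\B_n$ be the module generated by the diagrams of degree $n$, modulo the $\AS$ and $\IHX$ relations. These relations preserve $d$ and $k$, so
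\[
\B_n=\bigoplus_{d+k=n}\B_{d,k}.
\]
A clasper \emph{realizes} a diagram $D$ if it is obtained by embedding the oriented thickening of $D$ in $S^3\setminus O$ and ending each leg with a leaf which is a small $0$--framed positive meridian of $O$. We often write $C$ for the pair $(S^3,O)_C$.

A diagram of Euler degree $d\geq2$ consists of a trivalent graph $\Gamma$ with $d$ vertices, its \emph{core}, and of trees grafted on the edges of $\Gamma$. It is \emph{combed} if the edges of $\Gamma$ are oriented and every tree is a single leg lying on the left of its edge. A larger tree contains two legs adjacent to the same vertex, which makes the diagram vanish by $\AS$. So combed diagrams generate $\B_{d,k}$ for $d\geq2$.

\paragraph{Graphs without legs.}
Let $V$ be a functor from lattices to $R$--modules. Consider the pairs $(\Gamma,f)$, where $\Gamma$ is a diagram of degree $d$ with no leg and $f\in V(H^1(\Gamma))$. Take the module that they generate, modulo isomorphism of pairs, linearity in $f$, $\AS$ and $\IHX$. In the last relation, the cohomology groups of the three graphs are identified by collapsing the central edge. We denote this module by
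\begin{itemize}
\item $\Pol_{d,k}$ when $V(H)=\Sym^k(H\otimes R)$;
\item $\D_d$ when $V(H)$ is the group ring $R[H]$, whose basis is written $(t^v)_{v\in H}$.
\end{itemize}
An oriented edge $e$ of $\Gamma$ defines a class in $H^1(\Gamma)$, still denoted by $e$. So $\D_d$ is the module of connected graphs with edges labelled by Laurent polynomials used in \cite{GR,AM}; the holonomy relation is built into $H^1(\Gamma)$. Let $I^k\D_d$ be the span of the pairs $(\Gamma,f)$ with $f$ in the $k$--th power $I^k$ of the augmentation ideal.

\paragraph{Known results.}
We use the following facts from clasper calculus. For the first three, see \cite[Sections 2 and 8]{Hab} and \cite{GGP}, and also \cite{MM1} for the second one. For the last one, see \cite{Mas}.

\begin{theorem}\label{thcalculus}\
\begin{enumerate}[label=(\alph*)]
\item\label{calcsurj} For $n\geq2$, surgery on a realizing clasper gives a well-defined surjective map $\s_n:\B_n\to\Y_n$.
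\item\label{calclocal} Let $X$ be a handlebody. There is a linear map $\Lambda^3H_1(X;R)\to\F_1(X)/\F_2(X)$ that sends the \emph{trivector} of any Y--graph $T$ to $[X;T]$. Here the trivector is the wedge product of the leaves, ordered and oriented by an orientation of the surface $T$. Moreover, tree claspers with two nodes satisfy the $\IHX$ relation in $\F_2(X)/\F_3(X)$.
\item\label{calclink} Surgery on a Y--graph with leaves $a,b,c$ is equivalent to surgery on a two-component link $a\cup a^*$ in its neighborhood. The curve $a^*$ is a $0$--framed band sum of a meridian of $a$ and of a curve representing the commutator of $b$ and $c$.
\item\label{calcproduct} The module $\F_d$ is spanned by the products $(x_1-x_1')\cdots(x_r-x_r')$, where $x_i,x_i'\in\K$ are $Y_{d_i}$--equivalent, $d_i\geq1$ and $\sum d_i\geq d$. In particular, $\pi_N(\F_d)\subset G_N^d$.
\end{enumerate}
\end{theorem}

A loop in the complement of a knot is \emph{null} if its linking number with the knot is zero. A Y--graph or a handlebody is null if all its loops are. Let $\N_d\subset\F_d$ be the span of the brackets on at least $d$ null Y--graphs in $S^3\setminus O$. If a clasper $C$ realizes a diagram with core $\Gamma$, then linking numbers with $O$ define a class $v_C\in H^1(\Gamma)$.

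Let $Z$ be the Kontsevich--LMO invariant of $0$--framed knots in homology spheres. We view it as a series of uni-trivalent graphs through the wheeling isomorphism \cite{BLT}. Set
\[
z(M,K)=\log Z(M,K)-\log Z(S^3,O)\in\prod_n\B_n\otimes\Q.
\]
This invariant is additive under connected sum.

\begin{theorem}\label{thrational}\
\begin{enumerate}[label=(\alph*)]
\item\label{ratY} \textnormal{\cite[Theorem 7.11]{CHM}} The part of $z$ of degree less than $n$ is invariant under $Y_n$--equivalence. If $C$ realizes a diagram $D$ of degree $n\geq2$, then the degree $n$ part of $z(C)$ is $\pm D$, with a sign that depends only on $n$ and on the number of legs.
\item\label{ratnull} \textnormal{\cite{GR}} If $(M,K)-(S^3,O)\in\N_d$, then $z(M,K)$ has no term of Euler degree less than $d$. If $C$ realizes a graph $\Gamma$ of degree $d$ with no leg, then the Euler degree $d$ part of $z(C)$ is $\pm\sum_{k\geq0}\frac1{k!}(\Gamma,v_C^k)$, with a sign that depends only on $d$. Here a monomial in the oriented edges stands for the diagram having one leg on the left of each factor.
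\end{enumerate}
\end{theorem}

The references use the symmetrization map instead of the wheeling isomorphism. The two differ by gluing wheels, which increases both the degree and the Euler degree, so the statements are not affected.

\subsection{Strategy}

\paragraph{Reduction to knots.}
It is enough to work with the monoid $\K$.

\begin{lemma}\label{lemmareduction}
If $H_1(\Sigma)\neq0$, then $Y_n\K/Y_{n+1}$ embeds in $Y_n\IC(\Sigma)/Y_{n+1}$. If $g\geq1$ and $n\geq2$, then the kernel of $\s_n:\B_n\to\Y_n$ is a finite $p$--group that embeds in the kernel of the surgery map of $\Sigma_{g,1}$.
\end{lemma}
\begin{proof}
Embed $\Sigma\times[0,1]$ in $S^3\setminus O$ in a standard way, so that some simple closed curve $\alpha\subset\Sigma$ is a $0$--framed meridian of $O$. An annular neighborhood of $\alpha$ defines a monoid morphism $\iota:\K\to\IC(\Sigma)$. Replacing $\Sigma\times[0,1]$ by a homology cylinder defines a map $\rho:\IC(\Sigma)\to\K$. Both maps preserve all the $Y_j$--equivalences, and $\rho\circ\iota$ is the identity. This gives the first assertion.

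For $\Sigma=\Sigma_{g,1}$, take $\alpha$ in the symplectic basis. Then $\B_n$ is the direct summand of $\A_n(\Sigma)\otimes R$ made of the diagrams whose legs are all colored by $\alpha$, and the surgery map restricts to $\iota\circ\s_n$ on it. By Theorem \ref{thrational}\ref{ratY}, the kernel of $\s_n$ on $\B_n$ is torsion, so it is a finite $p$--group. Finally, localization at $p$ does not change $p$--primary torsion.
\end{proof}

\paragraph{Two filtrations.}
The group $G_N$ carries the $Y$--filtration $(G_N^j)_j$ and the filtration by the submodules $\pi_N(\N_d)$. The graded quotients of the first are generated by the modules $\B_j$. In Section \ref{secprelim}, we show that those of the second are generated by the modules $\D_d$, and that a leg on an edge $e$ corresponds to a factor $t^e-1$. So the number of legs is read in the filtration $(I^k\D_d)_k$.

\paragraph{Comparison of the presentations.}
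We obtain maps $\B_{d,k}\to I^k\D_d/I^{k+1}\D_d$. Over $\Q$, the substitution $t^v\mapsto\exp(v)$ inverts them, but it is not defined over $R$. In Section \ref{secthree}, we show that one of these maps has a kernel. In Section \ref{secseventeen}, we use an element of $\D_{32}$ which this substitution kills, and detect it with a branched covering.

\section{Preliminary results}\label{secprelim}

\subsection{Legs as cohomology classes}

\begin{lemma}\label{lemmalegsclasses}
For $d\geq2$, there are well-defined maps
\[
\B_{d,k}\longrightarrow\Pol_{d,k}\longrightarrow I^k\D_d/I^{k+1}\D_d
\]
that send a combed diagram with core $\Gamma$ and $k_e$ legs on each edge $e$ to $(\Gamma,\prod e^{k_e})$, and then to $(\Gamma,\prod(t^e-1)^{k_e})$.
\end{lemma}
\begin{proof}
The second map comes from the natural isomorphism $\Sym^k(H\otimes R)\cong I^k/I^{k+1}$. To define the first one, send a diagram to zero if one of its grafted trees is not a single leg. Otherwise, each leg orients the edge that carries it, by lying on its left, and we take the product of the corresponding classes. This respects $\AS$.

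Consider an $\IHX$ relation and its four outer branches. If one of them is a grafted tree with several legs, or if three of them are legs, then the three terms are sent to zero. In the remaining cases, each branch is a leg or belongs to the core. With two legs, the relation says that two factors commute. With one leg, it says that the three outgoing edges at a vertex add up to zero in $H^1(\Gamma)$. With no leg, it is an $\IHX$ relation of $\Pol_{d,k}$.
\end{proof}

We denote the composition of these two maps by $\theta_{d,k}$.

\subsection{Null surgeries}

The results of this subsection are versions over $R$ of results of \cite{GL,GR,Mou}. We give proofs, since the coefficient ring matters here.

We use Theorem \ref{thcalculus}\ref{calclocal} in the following way. Let $X\subset S^3\setminus O$ be a null handlebody, and fix $j$ null Y--graphs outside $X$. Inserting an element of $\F_i(X)$ in place of $X$ and taking the bracket with these $j$ graphs gives an element of $\N_{i+j}$.

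\paragraph{Linearity in a leaf.}
Let $T_1,\dots,T_d$ be disjoint null Y--graphs in $S^3\setminus O$, and let $l,l_2,l_3$ be the oriented leaves of $T_1$. The union of $l$ and of its edge is a \emph{lasso}. Let $E$ be the complement of $O$ and of all the $T_i$, this lasso excepted, with a base point next to the node of $T_1$. Let $\Pi\subset\pi_1(E)$ be the subgroup of null loops. When we replace the lasso by another one, we thicken the new graph so that its trivector is still (new leaf)$\,\wedge\,l_2\wedge l_3$.

\begin{lemma}\label{lemmaleaf}
There is a morphism $\beta:\Pi\to\N_d/\N_{d+1}$ such that replacing the lasso by any embedded lasso representing $\gamma\in\Pi$ gives a bracket of class $\beta(\gamma)$.
\end{lemma}
\begin{proof}
Apply Theorem \ref{thcalculus}\ref{calclocal} to a neighborhood of $T_1$. It shows that the class of the bracket does not depend on the thickening, and in particular not on the framings.

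Homotopic lassos differ by isotopies and by crossing changes of the lasso with itself. Such a crossing change is a band sum of one strand with a small meridian $c$ of the other. Let $X$ be a neighborhood of the union of $T_1$, of $c$ and of the band. It is a null handlebody. If one of the strands belongs to the edge, we perform the band sum on that strand, and the trivector in $X$ does not change. If both belong to $l$, the bracket changes by the bracket in which $l$ is replaced by $c$. We can join $c$ to the node by following the arc of $l$ that does not cross the disk bounded by $c$. Then $c$ is a trivial leaf, and this bracket vanishes. So $\beta$ is well defined.

Represent $\gamma_1$ and $\gamma_2$ by lassos that meet only at the base point. Let $X$ be a neighborhood of their union with the rest of $T_1$. This null handlebody contains a lasso representing $\gamma_1\gamma_2$, and the corresponding trivector is the sum of the other two. Hence $\beta$ is a morphism.
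\end{proof}

\paragraph{Removing the leaves.}
We now describe the quotients $\N_d/\N_{d+1}$.

\begin{lemma}\label{lemmaphi}
Let $d\geq1$. There is a linear map $\varphi_d:\D_d\to\N_d/\N_{d+1}$ that sends $(\Gamma,t^v)$ to the class of $C-(S^3,O)$, for any clasper $C$ realizing $\Gamma$ with $v_C=v$. The module $\N_d/\N_{d+1}$ is spanned by the image of $\varphi_d$ and by products of two elements of augmentation zero.
\end{lemma}
\begin{proof}
The pieces of $C$ are null, so $C-(S^3,O)\in\N_d$. Two realizations with the same class $v$ are homotopic in $S^3\setminus O$. They thus differ by isotopies, crossing changes of edges and full twists. A crossing change either preserves the class of a lasso or conjugates it in $\Pi$. So none of these moves changes the class of the bracket, by Lemma \ref{lemmaleaf}. The relations $\AS$ and $\IHX$ follow from Theorem \ref{thcalculus}\ref{calclocal}. For $\AS$, apply it to a neighborhood of one piece. For $\IHX$, apply it to the null handlebody made of a ball containing the central edge and of four handles around the adjacent leaves.

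Now take a bracket on $d$ null Y--graphs. Say that two leaves are \emph{paired} if they form a standard Hopf pair in a ball that meets no other leaf and no edge but their own. Assume that some leaf $l$ is not paired. Its lasso can be taken disjoint from these balls, and it is null-homotopic in $S^3\setminus O$. So its class is a product of conjugates of meridians of edges and of unpaired leaves. The meridian of an edge bounds a punctured torus around the leaf at which this edge ends. This torus is null, so all the conjugates of this meridian are commutators in $\Pi$, and $\beta$ kills them. We can therefore assume that $l$ is a small $0$--framed meridian of another unpaired leaf $l'$.

The lasso of $l'$ is then the product of a conjugate of a meridian of $l$ and of a loop that misses the disk bounded by $l$. Apply Lemma \ref{lemmaleaf} to $l'$. For the second factor, $l$ is trivial and the bracket vanishes. For the first one, $l$ and $l'$ are paired. By induction, we reduce to brackets in which all the leaves are paired.

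Up to sign, such a bracket comes from a clasper without leaves that realizes a possibly disconnected graph. If it is connected, the class is in the image of $\varphi_d$. Otherwise, we can move its components into disjoint layers of the cylinder by crossing changes of edges. The bracket is then the product of the brackets of the components.
\end{proof}

\paragraph{Removing the legs.}
It remains to locate the diagrams with legs in this description.

\begin{lemma}\label{lemmalegs}
There are constants $\varepsilon=\pm1$ and $c\in\Z$ with the following property. Let $C$ realize a combed diagram of Euler degree $d\geq2$, with core $\Gamma$ and $k_e$ legs on each edge $e$. Then $C-(S^3,O)$ belongs to $\N_d$, and its class modulo $\N_{d+1}$ is
\[
\varphi_d\Big(\Gamma,\ t^{v_C}\prod_e\big(\varepsilon\,t^{ce}(t^e-1)\big)^{k_e}\Big).
\]
\end{lemma}
\begin{proof}
The clasper $C$ has $d$ pieces associated with the vertices of the core, and one piece for each leg. Surgery on all the leg pieces gives a pair diffeomorphic to $(S^3,O)$. The core pieces are null in this pair, since clasper surgery preserves linking numbers. Their bracket is $C-(S^3,O)$, which thus belongs to $\N_d$.

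We prove the formula by induction on the number of legs. With no leg, it is the definition of $\varphi_d$. Otherwise, let $T$ be the piece of the first leg on some edge $e$. Its leaves are a meridian $m$ of $O$, a leaf $a$ paired with a leaf $l$ of a core piece, and a leaf $b$ paired with a leaf of the next piece. Replace $T$ by the link $a\cup a^*$ of Theorem \ref{thcalculus}\ref{calclink}, slide $l$ over $a^*$ and cancel $a\cup a^*$. The lasso of $l$ now represents a commutator of $m^{\pm1}$ and $b^{\pm1}$. This is the product of two conjugates of $b$ and $b^{-1}$ by consecutive powers of $m$.

Apply Lemma \ref{lemmaleaf} in the trivial pair obtained by surgery on the other leg pieces. The class of $C-(S^3,O)$ is that of $\varepsilon(C_1-C_0)$, where $C_0$ and $C_1$ realize the diagram with this leg removed, and
\[
v_{C_0}=v_C+ce,\qquad v_{C_1}=v_C+(c+1)e.
\]
The constants $\varepsilon$ and $c$ depend only on the local model around $T$, which is the same in all cases. The formula follows.
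\end{proof}

Fix $N$, and set $L_d=\pi_N(\N_d)$. Let $L_d^k\subset G_N$ be the span of the claspers that realize combed diagrams of Euler degree $d$ with $k$ legs. For odd $d$, this span is zero.

\begin{corollary}\label{corfiltrations}
For $d\geq2$, we have $L_d\subset G_N^d$, $L_d=L_d^0+L_{d+1}$ and $L_d^k\subset L_d\cap G_N^{d+k}$. Moreover, let $y\in L_d^k$ be a combination of such claspers, and let $D\in\B_{d,k}$ be the corresponding combination of diagrams. If $\theta_{d,k}(D)=0$, then $y\in L_d^{k+1}+L_{d+1}$.
\end{corollary}
\begin{proof}
The first three assertions follow from Theorem \ref{thcalculus}\ref{calcproduct} and Lemmas \ref{lemmaphi} and \ref{lemmalegs}. The edges generate $H^1(\Gamma)$, and $v_C$ can be chosen arbitrarily. So Lemma \ref{lemmalegs} shows that, for all $k$, the image of $L_d^k$ in $L_d/L_{d+1}$ is $\pi_N\varphi_d(I^k\D_d)$. It also shows that the image of $y$ is $\pi_N\varphi_d(\kappa)$, for some $\kappa\in I^k\D_d$ that lifts $\varepsilon^k\theta_{d,k}(D)$. If $\theta_{d,k}(D)=0$, then $\kappa\in I^{k+1}\D_d$.
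\end{proof}

\section{Case of diagrams with three loops}\label{secthree}

In this section, we set $k_p=(2p-1)(p^2+p+1)$. This integer is odd.

\subsection{Structure of the modules of Euler degree 4}

Our first goal is the following statement.

\begin{proposition}\label{prophidden}
There is a combed diagram $D_p$ which is non zero in $\B_{4,k_p}$ and satisfies $\theta_{4,k_p}(D_p)=0$.
\end{proposition}

Such a diagram has to be torsion: Moskovich and Ohtsuki proved that $\B_{4,k}\otimes\Q=0$ for odd $k$ \cite{MO}. The proposition will follow from two lemmas, for which we fix some notation.

Let $\Tet$ be the $1$--skeleton of a tetrahedron, with the cyclic orders given by the boundary sphere. The oriented boundaries $F_0,\dots,F_3$ of the faces generate $H_1(\Tet)$ and add up to zero. We write a class $a\in H^1(\Tet)$ as $(a_0,\dots,a_3)$, where $a_i=a(F_i)$. The automorphism group of $\Tet$ is generated by reflections. A reflection reverses the four cyclic orders, so it produces no sign. It sends $F_i$ to $-F_{\sigma(i)}$ for a transposition $\sigma$, so it has determinant $1$ on $H_1(\Tet)$.

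Let $\{i,j,k,l\}=\{0,1,2,3\}$. Collapsing the edge common to $F_i$ and $F_j$ gives a graph $Q$ with one $4$--valent vertex, in which $F_i$ and $F_j$ are bigons. One resolution of this vertex is the \emph{necklace}, a square with two opposite sides doubled. The other two are tetrahedra. They are exchanged by the automorphism $\tau$ of $Q$ that swaps the two edges of $F_i$. On homology,
\begin{equation}\label{eqtau}
\tau:(F_i,F_j,F_k,F_l)\longmapsto(-F_i,\ F_j,\ F_k+F_i,\ F_l+F_i).
\end{equation}
This map has determinant $-1$.

\begin{lemma}\label{lemmasymmetry}
For all $a\in H^1(\Tet)$, we have $(\Tet,t^a)=(\Tet,t^{-a})$ in $\D_4$.
\end{lemma}
\begin{proof}
We use Selling's reduction procedure. Set $o(a)=(\Tet,t^a)-(\Tet,t^{-a})$. The planar reflection of the necklace whose axis crosses the four doubled edges acts by $-1$ on homology and reverses the four cyclic orders. So the labels $t^v$ and $t^{-v}$ on the necklace give the same element of $\D_4$. Subtracting the $\IHX$ relations on $Q$ for the labels $t^a$ and $t^{-a}$, we get
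\[
o(a)=\pm o(a\circ\tau).
\]
By \eqref{eqtau}, passing from $a$ to $a\circ\tau$ changes $\sum a_m^2$ by $2a_i(a_i+a_k+a_l)=-2a_ia_j$. By induction on $\sum a_m^2$, we can thus assume that no two coordinates of $a$ have a positive product. Then two coordinates vanish. The reflection that exchanges the corresponding faces sends $a$ to $-a$, so $o(a)=0$.
\end{proof}

Set $q=p^3$. The Moore determinant
\[
\Delta(x,y,z)=\det\begin{pmatrix}x&y&z\\x^p&y^p&z^p\\x^{p^2}&y^{p^2}&z^{p^2}\end{pmatrix}
\]
is an alternating $\Z$--trilinear form on $\Fq$. For a graph $\Gamma$ with three loops, a morphism $\phi:H^1(\Gamma)\to\Fq$ therefore defines a morphism $\Delta_\phi:\Lambda^3H^1(\Gamma)\to\Fq$. It also defines an evaluation $f\mapsto f(\phi)$ on $\Sym^k(H^1(\Gamma)\otimes R)$.

Fix a generator $\omega(\Tet)$ of $\Lambda^3H^1(\Tet)$. If $\Gamma$ is isomorphic to $\Tet$, transport this generator to $\Gamma$ and multiply it by $-1$ for each vertex at which the cyclic orders differ. By the above description of the automorphisms, the result $\omega(\Gamma)$ does not depend on the isomorphism. For the other trivalent graphs of degree $4$, set $\omega(\Gamma)=0$. This is the familiar tetrahedron class of Kontsevich's graph complex.

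\begin{lemma}\label{lemmaweight}
For every $k$, the formula
\[
W(\Gamma,f)=\sum_{\phi:H^1(\Gamma)\to\Fq}\Delta_\phi\big(\omega(\Gamma)\big)^{p-2}f(\phi)
\]
defines a linear map $W:\Pol_{4,k}\to\Fq$.
\end{lemma}
\begin{proof}
The formula is invariant under isomorphisms and linear in $f$. It respects $\AS$ because $p-2$ is odd. An $\IHX$ relation that involves no tetrahedron is sent to zero.

The other $\IHX$ relations come from $Q$. Write such a relation as $\Gamma_1+\Gamma_2+\Gamma_3=0$, with suitable cyclic orders, where $\Gamma_3$ is the necklace. Up to $\AS$, this sum is antisymmetric in the four half-edges at the $4$--valent vertex. The automorphism $\tau$ exchanges two of these half-edges and reverses the cyclic order at exactly one trivalent vertex. So it preserves the sum, and it fixes the element $\omega(\Gamma_1)+\omega(\Gamma_2)$ of $\Lambda^3H^1(Q)$. Since $\tau$ has determinant $-1$, this element is zero. Hence $W(\Gamma_1,f)=-W(\Gamma_2,f)$, while $W(\Gamma_3,f)=0$.
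\end{proof}

\begin{proof}[Proof of Proposition \ref{prophidden}]
Choose oriented edges $e_0,e_1,e_2$ of $\Tet$ such that $e_0\wedge e_1\wedge e_2=\omega(\Tet)$. Let $D_p$ be the combed diagram with $m_i=q-1-p^i(p-2)$ legs on $e_i$ for $i=0,1,2$, and no other leg. It has $3(q-1)-(p-2)(1+p+p^2)=k_p$ legs. The value of $W$ on its image in $\Pol_{4,k_p}$ is
\[
\sum_{x,y,z\in\Fq}\Delta(x,y,z)^{p-2}x^{m_0}y^{m_1}z^{m_2}.
\]
For $m>0$, the sum $\sum_{x\in\Fq}x^m$ equals $-1$ if $q-1$ divides $m$, and $0$ otherwise. In the above polynomial, all the exponents lie strictly between $0$ and $2(q-1)$. So the only monomial of $\Delta^{p-2}$ that contributes is $(xy^pz^{p^2})^{p-2}$. It is the leading monomial for the lexicographic order with $z>y>x$, and its coefficient is $1$. The sum equals $-1$, so $D_p\neq0$.

Set $f=\prod(t^{e_i}-1)^{m_i}$, and let $\bar f$ be its image under $t^v\mapsto t^{-v}$. Since $k_p$ is odd, $f+\bar f$ belongs to $I^{k_p+1}$. By Lemma \ref{lemmasymmetry}, $2(\Tet,f)=(\Tet,f+\bar f)$. Hence $\theta_{4,k_p}(D_p)=0$.
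\end{proof}

\subsection{On the maps $\s_n$}

The relation that kills $D_p$ holds up to surgeries with more loops, which may have a smaller degree. To control them, we argue by contradiction.

\begin{proposition}\label{propkernel}
The map $\s_j:\B_j\to\Y_j$ is not injective for some $j$ with $2\leq j\leq k_p+4$.
\end{proposition}
\begin{proof}
Set $n=k_p+4$ and $G=G_{n+1}$, and use the notation of Corollary \ref{corfiltrations} with $N=n+1$. Assume that $\s_j$ is injective for $2\leq j\leq n$. Write $\B_j^{\geq d}$ for the sum of the components of $\B_j$ of Euler degree at least $d$. We claim that, for $d\geq5$ and $2\leq j\leq n$,
\begin{equation}\label{eqstrict}
\text{the image of $L_d\cap G^j$ in $\Y_j$ is contained in $\s_j(\B_j^{\geq d})$.}
\end{equation}
If $d>j$, this image is zero, since $L_d\subset G^d$. In particular, the claim holds for $d>n$. We proceed by decreasing induction on $d$.

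Let $d\leq j$ and $x\in L_d\cap G^j$. We first show that $x\in L_d^k+L_{d+1}$ for all $k\leq j-d$. For $k=0$, this is Corollary \ref{corfiltrations}. Suppose that $x=y+x'$, with $y\in L_d^k$, $x'\in L_{d+1}$ and $d+k<j$. Write $y$ as a combination of claspers, and let $D\in\B_{d,k}$ be the corresponding combination of diagrams. The element $x'$ lies in $L_{d+1}\cap G^{d+k}$. By induction, its class in $\Y_{d+k}$ is $\s_{d+k}(D')$ for some $D'\in\B_{d+k}^{\geq d+1}$. The class of $x$ in $\Y_{d+k}$ is zero, so injectivity gives $D+D'=0$. Comparing Euler degrees, we get $D=0$. Corollary \ref{corfiltrations} then gives $x\in L_d^{k+1}+L_{d+1}$.

We can thus write $x=y+x'$ with $y\in L_d^{j-d}$ and $x'\in L_{d+1}\cap G^j$. The induction hypothesis, applied to $x'$, proves \eqref{eqstrict}.

Now let $x\in G^n$ be the class of a clasper realizing $D_p$. By Proposition \ref{prophidden} and Corollary \ref{corfiltrations}, $x$ belongs to $L_4^{k_p+1}+L_5$. The first summand is contained in $G^{n+1}=0$, so $x\in L_5\cap G^n$. By \eqref{eqstrict}, $\s_n(D_p)=\s_n(D')$ for some $D'\in\B_n^{\geq5}$. Injectivity gives $D_p=D'$, and comparing Euler degrees gives $D_p=0$. This contradicts Proposition \ref{prophidden}.
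\end{proof}

\section{Case of diagrams with seventeen loops}\label{secseventeen}

The main result of this section is the following.

\begin{proposition}\label{proptorsion}
For infinitely many $n$, there is a torsion element of $\B_n$, made of diagrams with at most seventeen loops, whose image under $\s_n$ is not zero.
\end{proposition}

The number seventeen comes from the next theorem.

\begin{theorem}[Vogel \cite{Vog}, Patureau-Mirand \cite{PM}]\label{thVogel}
There are finitely many connected trivalent graphs $\Gamma_i$ of degree $32$, with non separating oriented edges $e_i$, and integers $c_i$, such that:
\begin{enumerate}
\item $\sum c_i\Gamma_i\neq0$ in $\B_{32,0}\otimes\Q$;
\item for every $k\geq1$, adding $k$ legs on the left of each $e_i$ turns $\sum c_i\Gamma_i$ into zero in $\B_{32,k}\otimes\Q$.
\end{enumerate}
\end{theorem}

We recall where this comes from. Vogel's algebra acts on connected diagrams by insertion at any trivalent vertex. It contains an element $r$ of degree $15$ that annihilates the triangle, and whose insertion in the theta graph is not zero. This insertion is $\sum c_i\Gamma_i$, and $e_i$ is an edge of the theta graph. With $k\geq1$ legs on this edge, the theta graph becomes a wheel with a bubble, which is a multiple of a wheel with a triangle inserted. So $r$ annihilates it.

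\subsection{An invariant of branched coverings}

For a rational homology sphere $M$, let $\lambda(M)\in\B_{32,0}\otimes\Q$ be the part with $32$ vertices of the logarithm of the \AA rhus integral \cite{BGRT}. It is additive under connected sum. By the universality of this invariant (see \cite{BGRT} and \cite[Theorem 7.11]{CHM}), it vanishes on $\F_{33}(S^3)$. Moreover, $\lambda(S^3_C)=\pm\Gamma$, with a fixed sign, when $C$ realizes a graph $\Gamma$ of degree $32$ with no leg.

For $(M,K)\in\K$, let $\nu(M,K)$ be the value of $\lambda$ on the $p$--fold cyclic covering of $M$ branched along $K$, which is a rational homology sphere. The invariant $\nu$ is additive, and we extend it linearly to $R[\K]$. Such invariants were studied by Garoufalidis and Kricker \cite{GK}, and the next lemma is a simple case of their computations.

\begin{lemma}\label{lemmacover}
The invariant $\nu$ vanishes on $\N_{33}$. Let $C$ realize a graph $\Gamma$ of degree $32$ with no leg. Then $\nu(C)=\pm p\,\Gamma$, with a fixed sign, if $C$ lies in a ball disjoint from $O$. If $v_C$ is non zero modulo $p$, then $\nu(C)=0$.
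\end{lemma}
\begin{proof}
The branched covering of $(S^3,O)$ is $S^3$. A null Y--graph lifts to $p$ disjoint Y--graphs, and the surgery lifts to the surgery on these graphs. So a bracket on $d$ null Y--graphs lifts to an alternating sum over $d$ families of Y--graphs. Such a sum belongs to $\F_d(S^3)$, as one sees by adding the graphs of each family one at a time. This proves the first assertion.

If $C$ lies in a ball, the covering is the connected sum of $p$ copies of $S^3_C$. If $v_C$ is non zero modulo $p$, the preimage of $C$ is a connected clasper with $32p$ nodes, so $\lambda$ vanishes on the surgered manifold.
\end{proof}

We now show that $\nu$ is $p$--adically continuous for the $Y$--filtration. We first record the shape of the surgery formula for $\lambda$.

\begin{lemma}\label{lemmaformula}
There are a finitely generated $R$--submodule $\Lat\subset\B_{32,0}\otimes\Q$ and an element $\lambda_0\in\Lat$ with the following property. For every framed oriented link $L\subset S^3$, there is a polynomial $P_L$, of degree at most $48$ and with coefficients in $\Lat$, in variables indexed by the pairs of components of $L$, such that
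\[
\lambda(S^3_{L'})=|L'|\,\lambda_0+P_L(A_{L'}^{-1})
\]
for every sublink $L'$ whose linking matrix $A_{L'}$ is invertible. Here $|L'|$ is the number of components, and $A_{L'}^{-1}$ is extended by zero to the other components of $L$.
\end{lemma}
\begin{proof}
Write $L$ as the closure of a string link, and take the strutless part of its normalized and symmetrized Kontsevich integral. The \AA rhus integral glues all the legs in pairs, with weights given by the entries of $-A_L^{-1}$. Its logarithm is obtained by keeping the connected graphs. Only terms with $32$ trivalent vertices contribute to $\lambda$, and they have at most $96$ legs. This defines $P_L$. Deleting a strand amounts to discarding the terms with a leg of the corresponding color, so the same polynomial serves for all the sublinks.

Each term involves at most $96$ colors. So its coefficient is the value, on a sub-string link, of one of finitely many rational finite type invariants of framed string links with at most $96$ strands. The values of such an invariant generate a finitely generated group, since there are finitely many chord diagrams in each degree. This gives a module $\Lat$ independent of $L$.

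It remains to subtract the contribution of a $(\pm1)$--framed unknot for each positive or negative eigenvalue of $A_{L'}$. The logarithms of these two contributions differ only by a multiple of the theta graph \cite{BL}. So the correction is $|L'|\lambda_0$ for some fixed $\lambda_0$, which we add to the generators of $\Lat$.
\end{proof}

\begin{lemma}\label{lemmacontinuity}
The invariant $\nu$ takes its values in $\Lat$. If $b\geq1$ and $N>96pb$, then it induces a linear map $G_N\to\Lat/p^b\Lat$.
\end{lemma}
\begin{proof}
Let $C$ be a connected clasper with $N$ nodes in the exterior of $(M,K)\in\K$, and let $T_1,\dots,T_N$ be its pieces. Present $(M,K)$ by surgery on a link $L_0\subset S^3\setminus O$ with null components \cite{GK}. Its linking matrix $A_0$ is unimodular. After an isotopy, $C$ lies in $S^3\setminus(O\cup L_0)$.

Each $T_i$ has a leaf $a_i$ that comes from a Hopf pair and is thus null. By Theorem \ref{thcalculus}\ref{calclink}, we can replace $T_i$ by a link $a_i\cup a_i^*$, where $a_i^*$ is null-homologous in a neighborhood of $T_i$. So all the components of $L=L_0\cup\bigcup a_i\cup\bigcup a_i^*$ are null. With suitable orientations, the linking matrix of $L$ and its inverse have the form
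\[
A=\begin{pmatrix}A_0&B&0\\B^T&B'&\mathrm{Id}\\0&\mathrm{Id}&0\end{pmatrix},\qquad
A^{-1}=\begin{pmatrix}A_0^{-1}&0&-A_0^{-1}B\\0&0&\mathrm{Id}\\-B^TA_0^{-1}&\mathrm{Id}&B^TA_0^{-1}B-B'\end{pmatrix}.
\]
For $s\in\{0,1\}^N$, let $L_s$ be the union of $L_0$ and of the links $a_i\cup a_i^*$ with $s_i=1$. Denote by a subscript $s$ the restriction of a matrix to the components of $L_s$. The above formula shows that $(A_s)^{-1}=(A^{-1})_s$.

Every component of $L$ has $p$ lifts to the branched covering of $(S^3,O)$. The branched covering of $(S^3,O)_{L_s}$ is obtained by surgery on the preimage of $L_s$. We view the linking matrix $\tilde A$ of the preimage of $L$ as a matrix over the group ring of the deck group $\Z/p$. Its augmentation is $A$. So $\tilde A=A+U$, where the entries of $U$ lie in the augmentation ideal $J$. We have $J^p\subset(p)$, because $(t-1)^p\equiv t^p-1$ modulo $p$. Hence $\tilde A_s$ is invertible over the local ring $R[\Z/p]$, and
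\[
(\tilde A_s)^{-1}\equiv\sum_{j=0}^{pb-1}\big(-(A^{-1})_s\,U_s\big)^j(A^{-1})_s\pmod{p^b}.
\]
Taking $s=0$ in Lemma \ref{lemmaformula}, we see that $\nu(M,K)\in\Lat$.

An entry of the $j$--th term is a sum over the sequences of $2j+2$ components of $L$. The coefficient of a sequence does not depend on $s$, and the sequence contributes exactly when all its components lie in $L_s$. So, modulo $p^b$, each entry of $(\tilde A_s)^{-1}$, extended by zero, is a polynomial of degree at most $2pb$ in $s_1,\dots,s_N$. Apply Lemma \ref{lemmaformula} to the preimage of $L$. Modulo $p^b\Lat$, the function $s\mapsto\nu((S^3,O)_{L_s})$ is a polynomial of degree at most $96pb<N$. Its alternating sum over $\{0,1\}^N$ thus lies in $p^b\Lat$. This sum is $\nu((M,K)_C)-\nu(M,K)$.

So $\nu$ modulo $p^b\Lat$ is invariant under $Y_N$--equivalence. Since it is additive, it induces a linear map on $G_N$.
\end{proof}

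\subsection{On the groups $\Y_n$}

\begin{proof}[Proof of Proposition \ref{proptorsion}]
We use the notation of Theorem \ref{thVogel}. Realize each $\Gamma_i$ twice: by a clasper $C_i$ with $v_{C_i}=e_i$, and by a clasper $C_i'$ lying in a ball disjoint from $O$. Set
\[
\xi=\sum_ic_i\,(C_i-C_i')\in R[\K].
\]
By Theorems \ref{thrational}\ref{ratnull} and \ref{thVogel}, $z(\xi)$ has no term of Euler degree at most $32$. Since $e_i$ is non separating, its class is non zero modulo $p$. So Lemma \ref{lemmacover} gives
\[
\nu(\xi)=\pm p\sum c_i\Gamma_i\neq0.
\]
Let $\mathcal H\subset R[\K]$ be the span of the elements $C-(S^3,O)$, where $C$ realizes a combed diagram of Euler degree greater than $32$. By Lemma \ref{lemmalegs}, $\mathcal H\subset\N_{33}$. So $\nu$ vanishes on $\mathcal H$, and the elements of $z(\mathcal H)$ have no term of Euler degree at most $32$.

We construct powers $\alpha_n$ of $p$ and elements
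\[
\xi_n\in\alpha_n\xi+\mathcal H\qquad\text{with}\qquad\pi_n(\xi_n)=0,
\]
by induction on $n\geq32$. Start with $\alpha_{32}=1$ and $\xi_{32}=\xi$. Given $\xi_n$, the element $\pi_{n+1}(\xi_n)$ belongs to $\Y_n$. By Theorem \ref{thcalculus}\ref{calcsurj}, it can be written $\s_n(D_n'+D_n'')$, where $D_n'$ is made of diagrams of Euler degree at most $32$, and $D_n''$ of combed diagrams of Euler degree greater than $32$. By Theorem \ref{thrational}\ref{ratY}, the degree $n$ part of $z(\xi_n)$ is $D_n'+D_n''$, up to a sign on each component. But $z(\xi_n)$ has no term of Euler degree at most $32$. Hence $D_n'$ is a torsion element of $\B_n$.

Let $\mu_n$ be the order of $\s_n(D_n')$, which is a power of $p$. Let $\eta_n\in\mathcal H$ be a combination of claspers realizing $D_n''$. Set
\[
\xi_{n+1}=\mu_n(\xi_n-\eta_n),\qquad\alpha_{n+1}=\mu_n\alpha_n.
\]
Then $\pi_{n+1}(\xi_{n+1})=\mu_n\s_n(D_n')=0$, which completes the construction.

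By Lemma \ref{lemmacontinuity}, the element $\alpha_N\nu(\xi)=\nu(\xi_N)$ belongs to $p^b\Lat$ as soon as $N>96pb$. The module $\Lat$ is free of finite rank over $R$, and $\nu(\xi)\neq0$. So the sequence $(\alpha_N)$ is unbounded. Hence $\mu_n>1$, that is $\s_n(D_n')\neq0$, for infinitely many $n$.
\end{proof}

Theorem \ref{thmain} follows from Propositions \ref{propkernel} and \ref{proptorsion} and from Lemma \ref{lemmareduction}. We conclude with the case of knots in $S^3$.

\begin{proof}[Proof of Corollary \ref{corgrope}]
We use two theorems of Conant and Teichner. First, grope cobordism of class $n+1$ is generated by surgeries on connected claspers with $n$ nodes that have at least one leaf and whose leaves are meridians of the knot \cite{CT1}. In particular, it implies $Y_n$--equivalence. Second, let $\mathcal G_n$ be the group of knots that are grope cobordant of class $n+1$ to the unknot, up to grope cobordism of class $n+2$. Then the degree $n$ part of $z$ is injective on $\mathcal G_n\otimes\Q$ \cite{CT2}.

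Take $n>32$ and a torsion element $D\in\B_n$ as in Proposition \ref{proptorsion}. After multiplication by an integer prime to $p$, it is an integral combination of diagrams. Each of them has at least $n-32$ legs. So claspers realizing these diagrams define an element $x\in\mathcal G_n$. The degree $n$ part of $z(x)$ vanishes, so $x$ has finite order. Its image in $\Y_n$ is $\s_n(D)\neq0$, so this order is divisible by $p$. The corollary follows, with $c=n+2$.
\end{proof}

\begin{thebibliography}{BGRT}

\bibitem[AM]{AM} B. Audoux and D. Moussard, \emph{Toward universality in degree 2 of the Kricker lift of the Kontsevich integral and the Lescop equivariant invariant}, arXiv:1710.09730.

\bibitem[BGRT]{BGRT} D. Bar-Natan, S. Garoufalidis, L. Rozansky and D. Thurston, \emph{The \AA rhus integral of rational homology 3--spheres I, II}, Selecta Math. 8 (2002).

\bibitem[BL]{BL} D. Bar-Natan and R. Lawrence, \emph{A rational surgery formula for the LMO invariant}, Israel J. Math. 140 (2004).

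\bibitem[BLT]{BLT} D. Bar-Natan, T. Le and D. Thurston, \emph{Two applications of elementary knot theory to Lie algebras and Vassiliev invariants}, Geom. Topol. 7 (2003).

\bibitem[CHM]{CHM} D. Cheptea, K. Habiro and G. Massuyeau, \emph{A functorial LMO invariant for Lagrangian cobordisms}, Geom. Topol. 12 (2008).

\bibitem[CST]{CST} J. Conant, R. Schneiderman and P. Teichner, \emph{Geometric filtrations of string links and homology cylinders}, Quantum Topol. 7 (2016).

\bibitem[CT1]{CT1} J. Conant and P. Teichner, \emph{Grope cobordism of classical knots}, Topology 43 (2004).

\bibitem[CT2]{CT2} J. Conant and P. Teichner, \emph{Grope cobordism and Feynman diagrams}, Math. Ann. 328 (2004).

\bibitem[FMS]{FMS} Q. Faes, G. Massuyeau and M. Sato, \emph{On the Sp-structure of the torsion of the Lie algebra of homology cylinders}, arXiv:2609.26409.

\bibitem[GGP]{GGP} S. Garoufalidis, M. Goussarov and M. Polyak, \emph{Calculus of clovers and finite type invariants of 3--manifolds}, Geom. Topol. 5 (2001).

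\bibitem[GK]{GK} S. Garoufalidis and A. Kricker, \emph{Finite type invariants of cyclic branched covers}, Topology 43 (2004).

\bibitem[GL]{GL} S. Garoufalidis and J. Levine, \emph{Homology surgery and invariants of 3--manifolds}, Geom. Topol. 5 (2001).

\bibitem[GR]{GR} S. Garoufalidis and L. Rozansky, \emph{The loop expansion of the Kontsevich integral, the null-move and S-equivalence}, Topology 43 (2004).

\bibitem[Gou]{Gou} M. Goussarov, \emph{Finite type invariants and $n$--equivalence of 3--manifolds}, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999).

\bibitem[Hab]{Hab} K. Habiro, \emph{Claspers and finite type invariants of links}, Geom. Topol. 4 (2000).

\bibitem[HM]{HM} K. Habiro and G. Massuyeau, \emph{Symplectic Jacobi diagrams and the Lie algebra of homology cylinders}, J. Topol. 2 (2009).

\bibitem[Mas]{Mas} G. Massuyeau, \emph{Finite-type invariants of 3--manifolds and the dimension subgroup problem}, J. London Math. Soc. 75 (2007).

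\bibitem[MM1]{MM1} G. Massuyeau and J.-B. Meilhan, \emph{Characterization of $Y_2$--equivalence for homology cylinders}, J. Knot Theory Ramifications 12 (2003).

\bibitem[MM2]{MM2} G. Massuyeau and J.-B. Meilhan, \emph{Equivalence relations for homology cylinders and the core of the Casson invariant}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem[MO]{MO} D. Moskovich and T. Ohtsuki, \emph{Vanishing of 3--loop Jacobi diagrams of odd degree}, J. Combin. Theory Ser. A 114 (2007).

\bibitem[Mou]{Mou} D. Moussard, \emph{Finite type invariants of knots in homology 3--spheres with respect to null LP--surgeries}, Geom. Topol. 23 (2019).

\bibitem[NSS1]{NSS1} Y. Nozaki, M. Sato and M. Suzuki, \emph{Abelian quotients of the $Y$--filtration on the homology cylinders via the LMO functor}, Geom. Topol. 26 (2022).

\bibitem[NSS2]{NSS2} Y. Nozaki, M. Sato and M. Suzuki, \emph{On the kernel of the surgery map restricted to the 1--loop part}, J. Topol. 15 (2022).

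\bibitem[NSS3]{NSS3} Y. Nozaki, M. Sato and M. Suzuki, \emph{Torsion elements in the associated graded modules of filtrations over the Torelli group and the homology cylinders}, J. Topol. 18 (2025).

\bibitem[PM]{PM} B. Patureau-Mirand, \emph{Noninjectivity of the ``hair'' map}, Algebr. Geom. Topol. 12 (2012).

\bibitem[Vog]{Vog} P. Vogel, \emph{Algebraic structures on modules of diagrams}, J. Pure Appl. Algebra 215 (2011).

\end{thebibliography}

\end{document}
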